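\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\Qb{\overline{\mathbf Q}}
\def\la{\langle}
\def\ra{\rangle}
\def\g{{\mathfrak g}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Non-holomorphic Ikeda lifts and the algebraicity of cusp forms on $\Sp_{2r}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each partition of $r$ determines a family of discrete series of $\Sp_{2r}(\R)$, and a Fourier expansion for the corresponding cusp forms. The two extreme partitions give the holomorphic and the generic discrete series. For every partition, every level, and all weights far enough from the noncompact walls, we prove that the cuspidal eigenforms have algebraic Fourier coefficients. We do this by restricting non-holomorphic Ikeda lifts to a product of two symplectic groups. This gives a lift that preserves algebraicity, and its iterates, starting from Siegel modular forms, produce all the cusp forms in question that have a nonzero coefficient.
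\end{abstract}
\maketitle

\section{Introduction}
Holomorphic Siegel cusp forms are spanned by forms with algebraic Fourier coefficients, for a geometric reason. Pollack discovered that non-holomorphic forms can behave in the same way. In \cite{Pol21} he lifts Siegel modular forms to $\SO(4,4)$ and restricts the lifts to $G_2$, which yields quaternionic cusp forms with algebraic coefficients. He later proved that such forms span, on $G_2$ in even weight at least $6$ \cite{Pol22} and on the quaternionic groups of type $F_4$ and $E_n$ \cite{Pol24}. In all these results the expansion is along a unipotent group with at most two steps.

Behind them lies the question of which discrete series have an arithmetic theory of Fourier coefficients. It goes back to Carayol's work on automorphic cohomology \cite{Car}; see also \cite{GGK}. We establish such a theory on the symplectic groups, for unipotent groups with any number of steps.

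A discrete series $\pi$ of $\Sp_{2r}(\R)$ is given by integers $\lambda_1>\dots>\lambda_r>0$, each with a sign; all signs are $+$ in the holomorphic case. Let $a=(a_1\le\dots\le a_k)$ be a partition of $r$, and $\epsilon_1,\dots,\epsilon_k$ alternating signs. We say that $\pi$ has \emph{type} $(a,\epsilon)$ if the first $a_1$ entries have sign $\epsilon_1$, the next $a_2$ have sign $\epsilon_2$, and so on. The \emph{gap} of $\pi$ is the least of $\lambda_r$ and the differences between entries of opposite sign. Entries of the same sign may be consecutive.

These types correspond to the period domains with unimodal Hodge numbers $(a_1,\dots,a_k,a_k,\dots,a_1)$, which are the ones with a Hodge--Tate degeneration \cite{GGR}. For example, $a=(1,h)$ is the case of Calabi--Yau threefolds.

The relevant expansion is along the radical $N$ of the parabolic subgroup with Levi factor $\prod\GL_{a_i}$. In subsection \ref{ss:def} we attach to a cusp form $\varphi$ of type $\pi$ its Fourier coefficients $a_\varphi(t,g_f)$, for $t\in\Q_{>0}^{a_k}$ and $g_f\in\Sp_{2r}(\A_f)$. They lie in a space $\Wh(\pi)$ of archimedean Whittaker functionals. When $k=1$ they are the usual vector-valued coefficients, up to an algebraic normalization.

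\begin{theorem}\label{thm:main}
There is a constant $C(r)$ with the following property. Suppose $\Pi=\pi\otimes\Pi_f$ is a cuspidal automorphic representation of $\Sp_{2r}$ over $\Q$, where $\pi$ has type $(a,\epsilon)$ and gap at least $C(r)$. Then there are linearly independent $\ell_1,\dots,\ell_d\in\Wh(\pi)$ such that $\Pi_f$ is spanned by forms $\varphi$ with
\[a_\varphi(t,g_f)\in\Qb\,\ell_1+\dots+\Qb\,\ell_d\qquad\text{for all $t$ and $g_f$.}\]
\end{theorem}

For $k=1$ this is the $q$-expansion principle, and for $k=r$ it concerns ordinary Whittaker coefficients, which are locally unique. In between there is in general no local uniqueness at the finite places. As with Whittaker coefficients, we do not assert that every $\Pi$ has a nonzero coefficient. Proposition \ref{prop:exist} shows that for each type there are $\Pi$ of arbitrarily large gap that do.

The proof follows the plan of \cite{Pol21}: lift and then restrict. Ikeda \cite{Ike01} generalized the Saito--Kurokawa lift to all even degrees, and restricted his lifts to $\Sp\times\Sp$ to construct Miyawaki lifts \cite{Ike06}; see also \cite{Ato}, and \cite{GiS} for residual representations used as such kernels. We use the non-holomorphic members of the Arthur packet of an Ikeda lift, which we call \emph{kernels}. The resulting lift reverses the signs of the $\lambda_i$ below a point that we are free to choose. It can therefore merge the last two blocks.

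\begin{theorem}\label{thm:lift}
Let $\Pi$ be as above, with $k\ge2$ and with a nonzero Fourier coefficient. Then for some $m$, $\Pi$ is contained in the lift, by a kernel, of a cuspidal representation of $\Sp_{2r+2m}$ which has partition $(a_1,\dots,a_{k-2},a_{k-1}+m+a_k)$ and a nonzero Fourier coefficient. Iterating, $\Pi$ comes in $k-1$ steps from a holomorphic or antiholomorphic Siegel cusp form.
\end{theorem}

Section \ref{sec:gen} computes the Fourier coefficients of the lift. Section \ref{sec:arch} finds the archimedean correspondence from a quadratic relation in the enveloping algebra. In section \ref{sec:mod} we prove that the lift is surjective, adapting the method of Burger--Sarnak \cite{BS} and Harris--Li \cite{HL}, and deduce the theorems. We use Arthur's classification \cite{Art} for the existence of the kernels and for multiplicity one. We do not make $C(r)$ explicit, and we do not prove that the $\ell_j$ can be chosen independently of $\Pi$.

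\section{Generalities on the kernels}\label{sec:gen}
This section contains the part of the argument that concerns only the kernels.

\subsection{Definitions and notation}\label{ss:def}
Let $Z$ be a symplectic space of rank $n$, that is, of dimension $2n$. Identify $\mathfrak{sp}(Z)$ with $\Sym^2Z$. If $U\subset Z$ is isotropic, the radical of its stabilizer is $N_U=\exp(U\cdot U^\perp)$. A symmetric form $X$ on $Z$ is a linear form on $\mathfrak{sp}(Z)$, and we put $\psi_X(\exp xy)=\psi(X(x,y))$. The character $\psi$ of $\A/\Q$ is chosen so that holomorphic cusp forms have positive definite Fourier support. We write $\ind T$ for the number of negative eigenvalues of a form $T$, and $\omega_T$, $\theta_T$ for its Weil representation and theta functions. Whenever a Weil representation of odd rank occurs, the symplectic group is replaced by its double cover without comment. We put $[H]=H(\Q)\backslash H(\A)$.

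Let $G=\Sp(W)$, where $W=\bigoplus_{i=1}^k(U_i\oplus U_i^*)$ and $U_i$ has basis $u_{i,1},\dots,u_{i,a_i}$. Define $\iota:U_i\to U_{i+1}$ by $\iota u_{i,j}=u_{i+1,j}$. Let $N$ be the radical of the stabilizer of the flag $U_1\subset U_1+U_2\subset\cdots$. For $t\in\Q_{>0}^{a_k}$, let $T_t$ be the diagonal form on $U_k$ whose $j$th entry is $\epsilon_it_j$ when $a_{i-1}<j\le a_i$; here $a_0=0$. Let $X_t$ be the form on $W$ whose only nonzero blocks are
\[X_t|_{U_k}=T_t,\qquad X_t(u,w)=\la\iota u,w\ra\quad(u\in U_i,\ w\in U_{i+1}^*).\]
Every rational character of $N$ in the real Levi orbit of $\psi_{X_1}$ is rationally conjugate to some $\psi_{X_t}$. Let $g_t\in G(\R)$ be the diagonal element that multiplies each $u_{i,j}$ by $t_j^{-1/2}$.

Write $S(\pi)$ for the space of maps $\varphi:u\mapsto\varphi_u$ from $\pi$ to the cusp forms, and $\Wh(\pi)$ for the continuous $(N(\R),\psi_{X_1})$-equivariant functionals on the smooth vectors of $\pi$. The Fourier coefficient $a_\varphi(t,g_f)\in\Wh(\pi)$ is
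\[u\mapsto\int_{[N]}\varphi_u(ng_tg_f)\,\psi_{X_t}^{-1}(n)\,dn.\]
Call a finite-dimensional $\Qb$-subspace of a complex vector space a \emph{$\Qb$-structure} if it has a basis that is linearly independent over $\C$. Theorem \ref{thm:main} says that the coefficients of one nonzero $\varphi\in\Pi_f$ span a $\Qb$-structure, for then so do those of all its translates together.

We use two known facts.
\begin{enumerate}
\item[(A)] For a discrete series $\pi$ of the linear group, $S(\pi)$ is a multiplicity-free sum of irreducible representations \cite{Art,Moe,AMR}, each defined over $\Qb$ \cite{BHR}. So at a fixed level, any $\Qb$-rational endomorphism of one summand, extended by zero, is given by a Hecke operator with algebraic values.
\item[(B)] Holomorphic vector-valued cusp forms of integral or half-integral weight are spanned by forms with algebraic coefficients at all cusps \cite[\S\S9--10]{Shi00}. We call these forms \emph{algebraic}.
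\end{enumerate}
Together they give Theorem \ref{thm:main} for $k=1$.

\subsection{Degenerate principal series}
Fix a large $c\in\frac12+\Z$, and a cuspidal eigenform $\tau$ of level one and weight $2c+1$. Let $\chi_p$ be the unramified unitary character given by a Satake parameter of $\tau$. Write $I(Z)=I_\infty(Z)\otimes I_f(Z)$ for the normalized induction from the Siegel parabolic of $|\det|^{-c}$ at infinity and $\chi_p\circ\det$ at $p$. We allow a twist by a global quadratic character, and any sign character at infinity. If $n$ is odd, we take the genuine version. The algebraic-valued sections define a model of $I_f(Z)$ over $\Qb$, whose vectors we call algebraic.

We recall the structure at infinity \cite{KV79,Sah,LZ}. As the sign character varies, the unitarizable constituents of $I_\infty(Z)$ are $n+1$ representations $A^b=A^b(Z)$, $0\le b\le n$, and each occurs as a quotient. The representation $A^b$ is cohomologically induced from a character of $U(n-b,b)$, and $A^0$ is a holomorphic discrete series of scalar weight. Every $K$-type of $A^b$ has $n-b$ positive and $b$ negative entries, and those of the lowest $K$-type are within $n$ of $\pm c$. The spectrum of the Siegel radical in $A^b$ is carried by the nondegenerate forms of index $b$. For nondegenerate $T$, the space of $\psi_T$-functionals on $A^b$ is a line if $\ind T=b$, and is zero otherwise \cite{Wal88}.

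\begin{lemma}\label{lem:loc}
Work at any place, taking Hausdorff coinvariants at infinity. Let $U\subset Z$ be isotropic and $Z_1=U^\perp/U$.
\begin{enumerate}
\item If $T$ is a nondegenerate form on $U$, the $(\Sym^2U,\psi_T)$-coinvariants of $I(Z)$ are $\omega_T\otimes I(Z_1)$.
\item Let $z:U\to Z_1$ be injective, and define $\psi_z$ on $N_U$ by $\psi_z(\exp uw)=\psi(\la z(u),w\ra)$. The $(N_U,\psi_z)$-coinvariants vanish unless $z(U)$ is isotropic. In that case they are $I(Z_2)$, where $Z_2=z(U)^\perp/z(U)$. The stabilizer of $\psi_z$ in $\GL(U)\times\Sp(Z_1)$ acts through $\Sp(Z_2)$, twisted by a half-integral power of $|\det_U|$ and a character of finite order of $\det_U$.
\end{enumerate}
At the finite places the quotient maps are defined over $\Qb$.
\end{lemma}
\begin{proof}
View $I(Z)$ as sections over the Lagrangians $\Lambda\subset Z$. The stabilizer of $\Lambda$ has Lie algebra $\Lambda\cdot Z$. If $0\ne u\in\Lambda\cap U$, our character is nontrivial on $u\cdot U$ in case (1), and on $u\cdot U^\perp$ in case (2). So these strata contribute nothing. At infinity neither do their normal jets, on which these groups act unipotently.

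The open set $\Lambda\cap U=0$ fibres over the Lagrangians $\Lambda_1\subset Z_1$, and each fibre is an $N_U$-orbit with stabilizer $\exp(U\cdot\Lambda_1)$. In case (1) the coinvariants of a fibre are a Schr\"odinger model of $\omega_T$; compare \cite{Ike94}. In case (2) they are a line if $z(U)\subset\Lambda_1$, and zero otherwise. This locus is the variety of Lagrangians of $Z_2$. The equations $\la z(U),\Lambda_1\ra=0$ generate its ideal, so no normal derivatives survive. In each case the modulus character changes the exponent $(n+1)/2$ into the one for the smaller space. The maps are given by restriction and integration, which proves the remaining assertions.
\end{proof}

\subsection{Kernels}
A \emph{kernel of index $b$} on $Z$ is a nonzero equivariant map $v\mapsto\Theta_v$ from $A^b(Z)\otimes I_f(Z)$ to the square-integrable automorphic forms.

Let $n$ be even, and take no quadratic twist. Then $I_f(Z)$ is irreducible \cite{KR}, and is the unramified representation with Arthur parameter $\tau[n]\boxplus1$. The packet at infinity consists of the $A^b$ \cite{AMR}. The sign attached to $A^b$ depends only on $n$ and $b$, and the multiplicity formula \cite[Theorem 1.5.2]{Art} asks that it equal the root number $(-1)^{c+1/2}$ of $\tau$. Hence a kernel of index $b$ exists for all large $c$ in one class modulo $2$.

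\begin{proposition}\label{prop:red}
Let $\Theta$ be a kernel of index $b$, and let $\beta$ be one of the quotient maps of Lemma \ref{lem:loc}.
\begin{enumerate}
\item The $\psi_T$-coefficient of $\Theta$ is $(\theta_T\otimes\Theta')\circ\beta$, where $\Theta'$ is zero or a kernel of index $b-\ind T$ on $Z_1$.
\item If $z(U)$ is isotropic, the $\psi_z$-coefficient is $\Theta'\circ\beta$, where $\Theta'$ is zero or a kernel of index $b-\dim U$ on $Z_2$.
\item Some nondegenerate Siegel Fourier coefficient of $\Theta$ is nonzero.
\end{enumerate}
\end{proposition}
\begin{proof}
The lemma, together with the theta decomposition of Jacobi forms \cite{Ike94}, gives a map $\Theta'$ from $I(Z_1)$ or $I(Z_2)$ to automorphic forms. Let $n'$ be the rank of this space. The central exponents of $I_p$ along the maximal parabolic with factor $\GL_j$ have real parts
\[-\tfrac12\bigl(i(n'-i)+(j-i)(n'-j+i)\bigr),\qquad 0\le i\le j.\]
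These are negative, except for the characters of $\GL_{n'}$ coming from $\chi_p^{\pm1}$. A constant term with such an exponent would be invariant under $\SL_{n'}(\A)$. It would give a Hecke character equal to $\chi_p^{\pm1}$ for almost all $p$, which is impossible as $\tau$ is cuspidal. So $\Theta'$ is square-integrable, and at infinity it factors through a sum of representations $A^{b'}$.

Compose $\beta_\infty$ with a $\psi_{T'}$-functional on $A^{b'}$, where $\ind T'=b'$. In case (1), evaluating $\omega_T$ at $0$, we get a $\psi_{T\oplus T'}$-functional on $A^b$. In case (2) we get a degenerate Whittaker functional for the nilpotent element given by $T'$ plus $\dim U$ hyperbolic planes. By \cite[Theorem A]{GGS}, a degenerate Whittaker functional yields a generalized one for the same element, which here is a Siegel functional. This determines $b'$.

For (3), take a nonzero $v$ whose component at $p$ has spectrum, under the Siegel radical, in a compact set of nondegenerate forms. On the adelic points with trivial $p$-component, $\Theta_v$ has only nondegenerate coefficients. These points are dense in $[\Sp(Z)]$.
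\end{proof}

\begin{proposition}\label{prop:alg}
Let $\Theta$ be an untwisted kernel of index $b$, with $n$ even and $n\ge2b+4$. Suppose that $U_k\subset Z$ and $\ind T_t=b$, and put $\sigma=A^0(Z_1)$. Write the $\psi_{T_t}$-coefficient of $\Theta_{g_tv}$ as
\[(\theta_{T_t}\otimes f_t)(\beta_\infty v_\infty\otimes\beta_{t,f}v_f),\]
where $\beta_{t,f}$ is algebraic, and $\beta_\infty:A^b\to\omega_{T_1}\otimes\sigma$ is independent of $t$ after rescaling by $t^{1/2}$. Then $f_t$ is cuspidal. There is a constant $\kappa\ne0$, independent of $t$, such that
\[\la f,f'\ra\in\kappa\,\Qb\]
whenever $f$ is the holomorphic form that $f_t$ attaches to an algebraic vector, and $f'$ is an algebraic cusp form of the same weight.
\end{proposition}
\begin{proof}
The form $f_t$ is square-integrable and tempered at infinity, so it is cuspidal \cite{Wal84}.

By Meyer's theorem, a rational form of rank $n$ and index $b$ is equivalent to $H\oplus T_+$, where $H$ is split of rank $2b$ and $T_+>0$. Apply Proposition \ref{prop:red}(1) to $H$. This gives a single holomorphic kernel, which by (A) and (B) is algebraic up to a scalar. The coefficient of $\Theta$ at $H\oplus T_+$ is the coefficient of this kernel at $T_+$, with $\omega_H$ evaluated at $0$. Now carry each form to the standard one by an element of $\GL_n(\Qb\cap\R)$. Then for algebraic $v_f$, all the nondegenerate coefficients of $\Theta$ are algebraic multiples of one functional on $A^b$. The choice of element affects only a sign. Applying this to the forms $T_t\oplus T'$, we see that $f$ is algebraic up to a constant independent of $t$.

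For an algebraic eigenform $f$ of large integral or half-integral weight, Shimura \cite[\S28]{Shi00} proves two things. First, $\la f,f'\ra/\la f,f\ra$ is algebraic. Second, $\la f,f\ra$ is an algebraic multiple of a critical value $L^S(s,f)$ of the standard $L$-function in its range of convergence, times a power of $2\pi i$ depending only on $s$, the degree and the weight.

Fix such an $s$, small compared with $c$. For our $f$, the number $L^S(s,f)$ is, apart from a possible factor $\zeta^S(s)$, a product of critical values of $L^S(\cdot,\tau\otimes\chi)$. Here $\chi$ is the quadratic character attached to the discriminant of $T_t$. Up to algebraic factors these values depend only on $\chi(-1)$ \cite{Shi77}, which is independent of $t$.
\end{proof}

\subsection{The Fourier coefficients of the lift}\label{ss:unfold}
From now on $k\ge2$. Replacing $\Pi$ by its complex conjugate if necessary, we assume $\epsilon_k=-$. Let $m$ be large and even. Let $G'=\Sp(W')$ have rank $r'=r+m$, and put
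\[Z=W\oplus W',\qquad M=r+r',\qquad n_-=a_{k-2}+a_{k-4}+\cdots,\qquad b=a_k+2n_-.\]
Let $\Theta$ be an untwisted kernel of index $b$ on $Z$. The \emph{lift} of a cusp form $F$ on $G'$ is
\[g\mapsto\int_{[G']}\Theta_v(g,h)\overline{F(h)}\,dh.\]

Write $W'=\bigoplus_{i<k}(U_i'\oplus U_i'^*)\oplus W_0$, where $U_i'$ has basis $u'_{i,j}$, $j\le a_i$. Then $W_0$ has rank $m+a_k$. Define $y_i:U_i\to U_i'$ by $y_iu_{i,j}=(-1)^iu'_{i,j}$, and let $g_t'\in G'(\R)$ multiply $u'_{i,j}$ by $t_j^{-1/2}$. Let $R=N_R\rtimes\Sp(W_0)$, where $N_R$ is the radical of the stabilizer of the flag $U_1'\subset U_1'+U_2'\subset\cdots$. Let $N^0$ be the kernel of the natural map $N_R\to U'_{k-1}\otimes W_0$.

Decompose $T_t=T_t'\oplus T_t''$, where $T'_t$ has rank $a_{k-1}$. Then $T_t''$ is negative definite. Define a character $\psi_t^0$ of $[N^0]$ in the same way as $\psi_{X_t}$, using the maps $\iota:U_i'\to U'_{i+1}$ and the form $T'_t$ on $U'_{k-1}$.

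\begin{proposition}\label{prop:unfold}
Put $Z^\natural=U_k\oplus U_k^*\oplus W_0$. There is a map $\beta^\natural$, composed of maps from Lemma \ref{lem:loc}(2), and a map $\Theta^\natural$ which is zero or a kernel of index $\ind T_t$ on $Z^\natural$, both independent of $t$, such that
\begin{equation}\label{eq:unfold}
\int_{[N]}\Theta_v(n,h)\psi_{X_t}^{-1}(n)\,dn=\sum_{\gamma\in R(\Q)\backslash G'(\Q)}\Theta^\flat_t(\gamma hv).
\end{equation}
Here $\Theta_t^\flat(v)$ is the $\psi_{T_t}$-coefficient of $\Theta^\natural_{\beta^\natural v}$ at the identity.

Let $\beta_t(v)\in\omega_{T_t}\otimes\sigma\otimes I_f(W_0)$ be the vector through which $\Theta_t^\flat(v)$ factors. The group $R$ acts on this space through $\psi_t^0$ and the inclusion of the Jacobi group of $T_t'$ in that of $T_t$. The function $h\mapsto\|\beta_t(hv)\|$ has compact support modulo $R(\A_f)$, and decreases rapidly modulo $R(\R)$.
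\end{proposition}
\begin{proof}
Write $W=U_1\oplus W_1\oplus U_1^*$ and $N_1=N\cap\Sp(W_1)$. Integrate first over $N\cap N_{U_1}$, and expand along $U_1\cdot W'$. The terms are the $\psi_z$-coefficients with $z=\iota+y$, $y\in\Hom(U_1,W')$. By Lemma \ref{lem:loc}, only those with $y(U_1)$ isotropic occur, and they are invariant under $N_{z(U_1)}(\A)$.

Suppose $y(u)=0$ with $u\ne0$. Then $N_{z(U_1)}$ contains the normal subgroup $\exp(\iota u\cdot(U_2^\perp\cap W_1))$ of $N_1$. Since $\psi_{X_t}$ is nontrivial on this subgroup, the term vanishes on integration over $[N_1]$. The remaining $y$ form the $G'(\Q)$-orbit of $y_1$.

Take $y=y_1$, and write $W'=U_1'\oplus W_1'\oplus U_1'^*$. Each $w\in W_1$ has a unique translate by $U_1'^*$ that is orthogonal to $z(U_1)$. This identifies $Z_2$ with $W_1\oplus W_1'$, equivariantly for $N_1\times\Sp(W_1')$. In $Z_2$ we have $y_1u=-\iota u$. So we are in the original situation, with $W_1$, $W_1'$ and a kernel of index $b-a_1$. After $k-1$ steps we reach \eqref{eq:unfold}, with index
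\[b-(a_1+\dots+a_{k-1})=a_k-a_{k-1}+a_{k-2}-\dots=\ind T_t.\]
The relations $y_iu=-\iota u$ give the action of $R$.

For the estimates, the Iwasawa decomposition reduces us to $h=(h_i)\in\prod\GL(U_i')$. The map $\beta_t$ transforms by characters under $U_i\cdot U_i'^*$, under $U_i'\cdot U_{i+1}'^*$, and under $\Sym^2U'_{k-1}$. After conjugation by $h$, these characters are given by
\[h_i^{-1},\qquad h_{i+1}^{-1}\iota h_i,\qquad {}^th_{k-1}T'_th_{k-1}.\]
By smoothness of $v$, these matrices are bounded on the support at the finite places. At infinity, repeated differentiation gives rapid decay in them. They bound $h_{k-1}^{\pm1}$, then $h_{k-2}^{\pm1}$, and so on, polynomially. This proves the estimates, and with them the absolute convergence of \eqref{eq:unfold}.
\end{proof}

By the last part of Lemma \ref{lem:loc}(2), $\beta^\natural$ intertwines $(g_t,g_t')$ with $g_t$, up to an algebraic scalar. So up to such a scalar, the archimedean part of $v\mapsto\beta_t(g_tg_t'v)$ is a fixed map
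\begin{equation}\label{eq:beta}
\beta^\flat:A^b\to\omega_{T_1}\otimes\sigma.
\end{equation}

\section{The archimedean correspondence}\label{sec:arch}
Choose $c$, in the class modulo $2$ for which the kernel exists, within $1$ of the midpoint between the last two blocks of $\lambda$. Let $\lambda'$ be $\lambda$ together with the \emph{string}
\[c+\tfrac{m-1}2,\ c+\tfrac{m-3}2,\ \dots,\ c-\tfrac{m-1}2.\]
Let $\pi'$ be the discrete series of $G'(\R)$ with entries $\lambda'$ in which the first $k-1$ blocks keep their signs, while the string and the last block have sign $+$. Its partition is $(a_1,\dots,a_{k-2},a_{k-1}+m+a_k)$. It has $n_-$ negative entries, and its gap is at least that of $\pi$.

\subsection{Regularity and positivity}\label{ss:reg}
We take $m$ large in terms of $r$, then an integer $s$ large in terms of $M$, and finally the gap large in terms of both. Let $H$ be the Hilbert space of $A^b(Z)$, and $H^s$ its Sobolev space of order $s$. These choices have three consequences.

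(i) By the Sobolev inequality, $v\mapsto\Theta_v$ extends to $H^s$, with exponent of growth bounded in terms of $M$. Proposition \ref{prop:unfold} extends too, with decay of any order fixed in advance. Indeed $f_t$ is cuspidal, so $\|\beta_t(v)\|$ is controlled by the growth of boundedly many derivatives of $\Theta_v$.

(ii) The $K$-finite matrix coefficients of a discrete series decay faster than any prescribed power of the norm once its gap is large enough \cite{Mil}. So for a discrete series of $G(\R)$ or $G'(\R)$ of large gap, the idempotents defined by its matrix coefficients preserve $H^s$.

(iii) An automorphic form that generates a discrete series is cuspidal if the gap is large compared with its exponent of growth. For the exponents of its constant terms are exponents of that discrete series \cite{Wal84}, and by (ii) they would force faster growth.

We will also use Sun's positivity theorem \cite{Sun}. Let $\rho$ be an irreducible unitary representation with real infinitesimal character. Then for $g\in\exp\mathfrak p$, the compression of $\rho(g)$ to a lowest $K$-type is positive definite. Let $w\ne0$ be a $K$-invariant vector in a tensor product of such lowest $K$-types. By the Cartan decomposition,
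\begin{equation}\label{eq:pos}
\int\la gw,w\ra\,dg>0
\end{equation}
whenever the integral converges absolutely.

\begin{lemma}\label{lem:occur}
\begin{enumerate}
\item Let $V$ have signature $(r'-2n_-,2n_-)$. Then some product of matrix coefficients of $\bar\pi$, $A^{a_k}(W)$ and $\omega_V$ has nonzero integral over $G(\R)$.
\item Let $V$ have signature $(p,2n_-)$, where $p\ge2r'$ is even and small compared with the gap. Then there is a nonzero continuous $G'(\R)$-map $\omega_V\to\pi'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ have signature $(p,q)$. Let $\mu_+$ and $\mu_-$ be polynomial representations of $K$ with at most $p/2$ and $q/2$ rows. By \cite{KV78}, $\omega_V$ contains the tensor product of a lowest weight module and a highest weight module with lowest $K$-types $\mu_+\otimes\det^{p/2}$ and $\mu_-^*\otimes\det^{-q/2}$. The product of these contains the $K$-type obtained by juxtaposing the two weights. Here $q=2n_-$ and $p$ is at least twice the rank. So we obtain $\mu\otimes\det^{(p-q)/2}$ for every $\mu$ with at most $n_-$ negative entries. The lowest $K$-type of $\pi'$ has this form, and \eqref{eq:pos} gives (2).

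For (1), take the extremal weight of the lowest $K$-type of $A^{a_k}(W)$ that is negative exactly on the last block. Subtract it, and also $(p-q)/2$, from the lowest $K$-type of $\pi$. Up to $O(M)$, the entries of the difference are $\pm\lambda_i-c$ on the first $k-1$ blocks and $c-\lambda_i$ on the last. Exactly $n_-$ of them are negative, so this weight is extremal in some $\mu$ as above. A tensor product contains the representation whose extremal weight is any sum of extremal weights of the factors \cite{Kum}. This gives the invariant vector needed in \eqref{eq:pos}.
\end{proof}

\subsection{The sign rule}
The space $Z_\C$ has an invariant Hermitian form, a multiple of $i\la z,\bar z\ra$. We normalize it to be positive on the weights $e_i$ of $K$ and negative on the weights $-e_i$.

Suppose $\rho$ is a discrete series of $G(\R)$ with entries $\lambda$, and $\delta=\pm1$. If $\lambda+\delta e_i$ is regular, the summand of $\rho\otimes W_\C$ with that infinitesimal character is the discrete series $\rho_{i,\delta}$ with the same signs. This is Zuckerman's translation principle.

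\begin{lemma}\label{lem:sign}
If $\rho$ has large gap, the product Hermitian form is definite on $\rho_{i,\delta}\subset\rho\otimes W_\C$. Its sign is $\delta$ times the sign of $\lambda_i$ in $\rho$.
\end{lemma}
\begin{proof}
Call this sign $\eta$, and let $W_\eta\subset W_\C$ be the sum of the weight spaces $\eta e_j$. The lowest $K$-type of $\rho_{i,\delta}$ embeds in the tensor product of that of $\rho$ with $W_\eta$. This gives a $K$-invariant vector $w\in\bar\rho_{i,\delta}\otimes\rho\otimes W_\eta$. The compression of $\exp\mathfrak p$ to $W_\eta$ is positive, so $\int\la gw,w\ra\,dg$ has sign $\eta$, as in \eqref{eq:pos}. Summands with other infinitesimal characters contribute nothing to this integral. By Schur orthogonality it therefore has the sign of the form on $\rho_{i,\delta}$.
\end{proof}

\begin{lemma}\label{lem:inf}
On $I_\infty(Z)$, the centre of $U(\g')$ acts through the surjection onto the centre of $U(\g)$ that corresponds to adjoining the string to an infinitesimal character.
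\end{lemma}
\begin{proof}
This is an identity of differential operators on the big cell, polynomial in the inducing parameter. So it suffices to check it on holomorphic representations of large scalar weight $w=c+(M+1)/2$. By the seesaw with $O(2w)$ and \cite{KV78}, these restrict to sums of products with lowest $K$-types $(\mu_i+w)_{i\le r}$ and $(\mu_1+w,\dots,\mu_r+w,w,\dots,w)$. The extra entries of the second infinitesimal character are $w-r-1,\dots,w-r'$, which is the string. Replacing $c$ by $-c$ changes the string only by an element of the Weyl group.
\end{proof}

Apply an idempotent from (ii) to a $K$-finite vector of $H$. By Lemma \ref{lem:inf} the result is an eigenvector for both centres. So it generates a finite direct sum of irreducible $\g\times\g'$-modules inside $H^s$. In particular, if $\rho\boxtimes\rho'$ occurs in $H$ and one factor is a discrete series of large gap, its Harish-Chandra module occurs in $H^s$.

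\begin{theorem}\label{thm:sign}
Suppose the irreducible representation $\rho\boxtimes\rho'$ occurs in $H$. If $\rho=\pi$ and $\rho'$ is tempered, then $\rho'=\pi'$. If $\rho'=\pi'$, then $\rho=\pi$.
\end{theorem}
\begin{proof}
The spectrum in $H$ of the Siegel radical of $G'$ is carried by nondegenerate forms $V$. By the Stone--von Neumann theorem, $H|_{G(\R)}$ is a direct integral of tensor products of $\omega_V$ with unitary representations. As $m$ is large, it is tempered. So in both cases $\rho$ and $\rho'$ are tempered with regular real infinitesimal characters $\lambda$ and $\lambda'$. Hence they are discrete series.

Let $E=\sum X_j\otimes X^j$ act on $H^s\otimes Z_\C$, where $X_j$, $X^j$ are dual bases of $\mathfrak{sp}(Z)$ for $\frac12\tr(XY)$. It is symmetric for the product Hermitian form. A Lagrangian $\Lambda\subset Z$ gives a two-step filtration of $I_\infty(Z)\otimes Z_\C$. Computing the Casimir operator on each step gives
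\[\Bigl(E+\tfrac{M+1}2\Bigr)^2=c^2.\]
Write $E+\frac{M+1}2=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ according to $Z=W\oplus W'$. The four blocks commute with $\g\times\g'$, and $B$ is adjoint to $C$. We have
\begin{equation}\label{eq:BC}
BC=c^2-A^2,\qquad CB=c^2-D^2.
\end{equation}
Again by the Casimir operator, $A=\delta\lambda_i+\frac{m+1}2$ on the summand of $\rho\otimes W_\C$ with character $\lambda+\delta e_i$. Likewise $D$ has the single eigenvalue $\delta\lambda'_i-\frac{m-1}2$ on the summand of $\rho'\otimes W'_\C$ with character $\lambda'+\delta e_i$.

\emph{The string has sign $+$ in $\rho'$.} Suppose two adjacent entries $x$ and $x+1$ of the string had opposite signs. Raising $x$ by $1$ then gives a nonzero summand of $\rho'\otimes W'_\C$, a limit of discrete series. On it the eigenvalue of $D$ lies strictly between $0$ and $c$. By \eqref{eq:BC}, $B$ embeds it in $H\otimes W_\C$. But its infinitesimal character does not contain $x$, contradicting Lemma \ref{lem:inf}. So the string has one sign. The $K$-types of $H$ have $b$ negative entries, so by interlacing those of $\rho'$ have at most $b$. Since $b<m$, the sign is $+$.

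\emph{The other entries.} Suppose $\lambda+\delta e_i$ is regular. By \eqref{eq:BC}, for $w\in\rho_{i,\delta}\boxtimes\rho'\subset H^s\otimes W_\C$ we have
\begin{equation}\label{eq:norm}
\la Cw,Cw\ra=\Bigl(c^2-\bigl(\delta\lambda_i+\tfrac{m+1}2\bigr)^2\Bigr)\la w,w\ra.
\end{equation}
The factor is negative if $\lambda_i$ lies above the string, and positive if it lies below. The $H$-components of the vectors $Cw$ span a quotient of $\rho_{i,\delta}\boxtimes(\rho'\otimes W'_\C)$. By Lemma \ref{lem:inf} this quotient is $\rho_{i,\delta}\boxtimes\rho''$, where $\rho''$ is obtained from $\rho'$ by moving the same entry by $\delta$. So this pair also occurs in $H$, and it has the same signs as $\rho\boxtimes\rho'$.

Repeat this move, raising the entries above the string and lowering those below it, and returning to $H^s$ each time. Since $\lambda_r$ is large, we may thus assume that all the $\lambda_i$ are far apart. Then both $\rho$ and $\rho'$ have large gap. Let $\eta$ and $\eta'$ be the signs of $\lambda_i$ in $\rho$ and $\rho'$. By Lemma \ref{lem:sign}, $\la w,w\ra$ has sign $\delta\eta$. The vector $Cw$ lies in the summand $\rho'$ of $\rho''\otimes W'_\C$, so $\la Cw,Cw\ra$ has sign $-\delta\eta'$. By \eqref{eq:norm}, $\eta'=\eta$ above the string and $\eta'=-\eta$ below it. This is the relation between $\pi$ and $\pi'$.
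\end{proof}

\subsection{Holomorphic Fourier--Jacobi coefficients}
For a holomorphic discrete series $\sigma'$ of $\Sp(W_0)(\R)$, put $\mathcal H_{\sigma'}=\Hom_{R(\R)}(\pi',\omega_{T'_1}\otimes\sigma')$, where $N^0$ acts on the target by $\psi^0_1$. For $F\in S(\pi')$, let $F^0_t$ send $u$ to the function
\[x\mapsto\int_{[N^0]}F_u(nxg_t')\psi_t^0(n)^{-1}\,dn\qquad\text{on }[R].\]

\begin{proposition}\label{prop:desc}
There is a finite set $\Sigma$ of holomorphic discrete series such that, under the theta decomposition,
\[F_t^0\in\bigoplus_{\sigma'\in\Sigma}\mathcal H_{\sigma'}\otimes\omega_{T'_t,f}\otimes S(\sigma').\]
Suppose the Fourier coefficients of $F$ span a $\Qb$-structure $\mathcal U$. Then there are $\Qb$-structures $\mathcal U_{\sigma'}\subset\mathcal H_{\sigma'}$ with the following property. For all $t$ and all translates of $F$, the tensor $F_t^0$ is a sum of products of elements of $\mathcal U_{\sigma'}$, algebraic Schwartz functions, and algebraic cusp forms.
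\end{proposition}
\begin{proof}
By Lemma \ref{lem:occur}(2), the $(N^0,\psi_1^0)$-coinvariants of $\omega_V$ map to those of $\pi'$ with dense image. We compute the former in the mixed model, as in \cite{GZ}. At the step $i\le k-2$, they are supported on the injections of $U_i'$ onto an isotropic subspace $\xi\subset V$, and the fibre is the Weil representation of $\xi^\perp/\xi$. At the last step they are supported on the isometric embeddings of $T_1'$. So they are sections of a bundle on which $\Sp(W_0)$ acts fibrewise, with fibre $\omega_{T_1'}\otimes\omega_{V_0}$. Here
\[\ind V_0=2n_--(a_1+\dots+a_{k-2})-\ind T_1'=0.\]
Thus $V_0$ is positive definite. The $K$-finite theta components of $F^0_t$ therefore generate sums of holomorphic discrete series, of weight at least $\frac12\dim V_0$. Their growth is bounded in terms of $M$. Taking $p$ large in Lemma \ref{lem:occur}, they are cuspidal by (iii).

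We show that only finitely many $\sigma'$ occur. For $d\in\mathcal H_{\sigma'}$ and $w\in\Wh(\sigma')$, put
\[[d,w]=(\mathrm{ev}_0\otimes w)\circ d\in\Wh(\pi').\]
This is nonzero if $d$ and $w$ are. Let $X'$ be the nilpotent element defining $\Wh(\pi')$. It is even, and is a Richardson element for the corresponding parabolic. The representation $\pi'$ is cohomologically induced from a finite-dimensional representation of a parabolic subalgebra of the same type. So the variety of its annihilator lies in the closure of the orbit of $X'$, which meets the Slodowy slice in a single point. Hence the finite $W$-algebra of $X'$ acts on $\Wh(\pi')$ through a finite-dimensional quotient \cite{Gin}. The Casimir operator of the second factor of $\omega_{T'_1}\otimes\sigma'$ comes from the enveloping algebra of the Jacobi group, and defines an element of this $W$-algebra. So it takes finitely many values on the $\sigma'$ with $\mathcal H_{\sigma'}\ne0$, and $\Sigma$ is finite.

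For the last statement we need the following fact. If $f_i\in S(\sigma_i')$ are linearly independent, then the tuples $(a_{f_i}(t,g_f))_i$ span $\bigoplus_i\Wh(\sigma'_i)$. Indeed, their span is stable under the real orthogonal group, because the rational points of each $O(T_t)$ are dense. Realize $\sigma_i'$ on vector-valued functions on the positive cone. If the span were proper, there would be smooth compactly supported functions $u_i$, not all zero, that annihilate it at every point of the cone. Then $\sum(f_i)_{u_i}$ would have no nonzero Fourier coefficient on the finite adelic points. These points are dense in $[\Sp(W_0)]$, so this form would vanish, contradicting independence.

Now apply an algebraic functional to the Schwartz factor of $F_t^0$. Write the result as $\sum d_i\otimes f_i$, with the $f_i$ algebraic and linearly independent. The coefficient of $F$ at $T'_t\oplus T_0$ is obtained from $F^0_t$ by evaluating the Schwartz function at $0$ and taking the coefficient at $T_0$. The Heisenberg translates of $\mathrm{ev}_0$ span the algebraic functionals on any finite-dimensional space of algebraic Schwartz functions. Hence $\sum_i[d_i,a_{f_i}(t_0,g_f)]\in\mathcal U$ for all $t_0$ and $g_f$. By the fact just proved, $[d_i,w]\in\mathcal U$ for every algebraic $w$. So we may take
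\[\mathcal U_{\sigma'}=\{d:[d,w]\in\mathcal U\text{ for all algebraic }w\}.\]
This is a $\Qb$-structure, because $d\mapsto[d,w]$ is injective for $w\ne0$.
\end{proof}

\section{Modular forms}\label{sec:mod}
We now combine the preceding results and prove the theorems of the introduction.

\subsection{Surjectivity of the lift}
\begin{proposition}\label{prop:nonzero}
Every cuspidal $\Pi$ with $\Pi_\infty=\pi$ pairs nontrivially with the restriction of $\Theta$ to $[G]$.
\end{proposition}
\begin{proof}
Diagonalize a nonzero nondegenerate coefficient of $\Theta$. This gives a rational form $V$ of signature $(r'-2n_-,2n_-)$ on a Lagrangian of $W'$ whose Fourier--Jacobi coefficient is nonzero. By Proposition \ref{prop:red}, that coefficient is $\theta_V\otimes\Theta'$ for a kernel $\Theta'$ of index $a_k$ on $W$. Suppose the proposition fails. Then for all $\phi\in\Pi$ and $f$ in the image of $\Theta'$, the rapidly decreasing function $\Psi=\bar\phi f$ integrates to zero against every theta function of $V$.

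Since $m$ is large, Weil's Siegel--Weil formula \cite{Weil} applies to $O(V)\times\Sp(W\oplus W^-)$. It shows that $\Psi$ integrates to zero against the corresponding Eisenstein series, restricted to $G\times G$. At a finite place the degenerate principal series is irreducible in the range of convergence \cite{KR,GaS}, so every section is allowed. At the primes of a finite set $S$, take sections that are approximate identities on the open orbit $G$. Then only the open orbit contributes. Letting $S$ grow, we obtain
\begin{equation}\label{eq:conv}
\int_{G(\R)}\bar\phi(xg)f(xg)\la\omega_V(g)\Phi,\Phi'\ra\,dg=0
\end{equation}
for all $x\in G(\A)$ and all archimedean $\Phi,\Phi'$.

We may translate $f$ by $G(\A_f)$ while keeping $\phi$ fixed. By strong approximation we may therefore replace $f(xg)$ in \eqref{eq:conv} by $f(yg)$, for a dense set of $y\in[G]$. The growth of $f$ is bounded in terms of $r$, and $m$ is large, so the integral is continuous in $y$. Thus it vanishes for all $x$ and $y$. Integrate against vectors of $\Pi$ in $x$ and conjugates of vectors of $\Theta'$ in $y$. It follows that every product of matrix coefficients of $\bar\pi$, $A^{a_k}(W)$ and $\omega_V$ has integral zero. This contradicts Lemma \ref{lem:occur}(1).
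\end{proof}

\begin{proposition}\label{prop:surj}
The lift of any $F\in S(\pi')$ consists of cusp forms of type $\pi$. If $\Pi$ has a nonzero Fourier coefficient, it is contained in the lift of an irreducible cuspidal $\Pi'$ with $\Pi'_\infty=\pi'$.
\end{proposition}
\begin{proof}
The lift of a $K$-finite form of type $\pi'$ is unchanged if we apply to $v$ the corresponding idempotent. By Theorem \ref{thm:sign}, the new vector generates a multiple of $\pi\boxtimes\pi'$. So the lift has type $\pi$, and it is cuspidal by (iii).

In the same way, Proposition \ref{prop:nonzero} gives an irreducible $\pi\boxtimes\rho'\subset H^s$ on which the pairing with $\Pi$ is nonzero. For $v_\infty$ in this module, $\Theta_v(g,h)$ is cuspidal in $g$. After applying a Hecke operator from (A) to $v_f$, it is nonzero and lies in $\Pi$ as a function of $g$. Since $\Pi$ has a nonzero coefficient, \eqref{eq:unfold} shows that $\beta^\flat$ is nonzero on $\pi\boxtimes\rho'$.

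By the decay in Proposition \ref{prop:unfold}, $\rho'$ therefore embeds in the representation unitarily induced from the representation $\omega_{T_1}\otimes\sigma$ of $R(\R)$. This is tempered, because $\sigma$ is a discrete series and $N_R(\R)$ is amenable. So $\rho'=\pi'$ by Theorem \ref{thm:sign}. Then $\Theta_v$ is also cuspidal in $h$, by (iii). Take any irreducible $\Pi'$ that is not orthogonal to it, and use (A).
\end{proof}

\subsection{Algebraicity}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:lift}]
We use induction on $k$, for all $r$ at once. The case $k=1$ is known. For $k\ge2$, we require the gap to be large enough for section \ref{sec:arch}, and for the case of $k-1$ blocks in rank $r+m$. If all the coefficients of $\Pi$ vanish there is nothing to prove. Otherwise take $\Pi'$ from Proposition \ref{prop:surj}. By induction, $\Pi'_f$ is spanned by forms whose coefficients span a $\Qb$-structure.

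Choose such a form $F$, and an algebraic $v_f$, for which the lift has a nonzero $\Pi$-component. By (A), after applying to $v_f$ a Hecke operator with algebraic values, we may assume that
\begin{equation}\label{eq:pure}
\int_{[G']}\Theta_{v\otimes v_f}(g,h)\overline{F_u(h)}\,dh=\varphi_{\mu(v,u)}(g)\qquad(v\in A^b,\ u\in\pi').
\end{equation}
Here $0\ne\varphi\in\Pi_f$, and $\mu:A^b\otimes\bar\pi'\to\pi$ is continuous with dense image. We show that the coefficients of $\varphi$ span a $\Qb$-structure.

Insert \eqref{eq:unfold} into \eqref{eq:pure}, unfold, and translate $h$ by $g_t'$. Up to an algebraic factor, $a_\varphi(t,g_f)(\mu(v,u))$ equals
\begin{equation}\label{eq:coef}
\int_{R(\A)\backslash G'(\A)}\ \int_{[R]}\Theta^\flat_t\bigl(x\,g_tg_t'\,h\,(v\otimes g_fv_f)\bigr)\,\overline{F_u(xg_t'h)}\,dx\,dh.
\end{equation}
The integral over $h_f$ is a finite sum with rational weights. In the inner integral, the integration over $[N^0]$ replaces $F$ by $F^0_t$. The integration over the rest of $[N_R]$ contracts the two factors $\omega_{T'_t}$. By Proposition \ref{prop:desc}, we are left with an algebraic combination of Petersson products on $[\Sp(W_0)]$ of the form
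\[\la f_t,\ f'\,\overline{\theta_{T''_t}}\ra,\qquad f'\in S(\sigma')\text{ algebraic},\quad\sigma'\in\Sigma,\]
with algebraic data at the finite places.

Since $T_t''<0$, the tensor product $\sigma'\otimes\bar\omega_{T_1''}$ is a direct sum of lowest weight modules with finite multiplicities. Only its $\sigma$-isotypic part contributes. Let $e_1,e_2,\dots$ be a basis, defined over $\Qb$, of the embeddings of $\sigma$.

We claim that each $e_j$ turns $f'\overline{\theta_{T''_t}}$ into an algebraic holomorphic form. Take as base point of the Siegel space the scalar matrix at which $e^{2\pi i\tr(Tz)}=e^{-\tr T}$. Evaluated at the identity, the $T$-coefficient of a $\Qb$-rational $K$-finite vector of $f'$ is then an algebraic multiple of $e^{-\tr T}$. The same holds for the theta function, and so for finite sums of products. This proves the claim. By Proposition \ref{prop:alg}, the contribution of each $e_j$ lies in $\kappa\Qb$.

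Let $d_i$ run over bases of the spaces $\mathcal U_{\sigma'}$, and let $e_j^\vee$ be the projections dual to the $e_j$. Each compatible pair $(i,j)$ defines an $R(\R)$-invariant sesquilinear form $b_{ij}$ on $A^b\times\pi'$. Namely, apply $\beta^\flat$ from \eqref{eq:beta} and $d_i$, contract the factors $\omega_{T'_1}$, and pair what is left by means of $e_j^\vee$. These forms are finite in number and do not depend on $t$ or $g_f$. They are linearly independent, because $\beta^\flat$ and $\bigoplus d_i$ have dense image. Put
\[B_{ij}(v,u)=\int_{R(\R)\backslash G'(\R)}b_{ij}(hv,hu)\,dh,\]
which converges by Proposition \ref{prop:unfold}. Then \eqref{eq:coef} gives
\begin{equation}\label{eq:final}
a_\varphi(t,g_f)\circ\mu\ \in\ \sum_{i,j}\Qb\,\kappa B_{ij}.
\end{equation}

It remains to see that the $B_{ij}$ are linearly independent. Suppose a linear combination $b_0$ of the $b_{ij}$ has integral zero. Let $R_1\subset G'$ be the stabilizer of $y_1$, and let $b_1$ be the integral of $b_0$ over $R(\R)\backslash R_1(\R)$. Average $v$ over $\exp(U_1\cdot W')(\R)$ against a Schwartz function. This multiplies $b_1(hv,hu)$ by an arbitrary Schwartz function of $h^{-1}y_1$. Since $h\mapsto h^{-1}y_1$ embeds $R_1\backslash G'$ in $\Hom(U_1,W')$, we get $b_1=0$. But $b_1$ is an integral of the same kind for $W_1\oplus W_1'$. After $k-1$ such steps, $b_0=0$.

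Composition with $\mu$ is injective, so \eqref{eq:final} shows that the coefficients of $\varphi$ span a $\Qb$-structure. This proves Theorem \ref{thm:main}.

Finally, $\varphi$ has a nonzero coefficient. By \eqref{eq:coef}, some translate of $F$ has $F_t^0\ne0$. The components of $F_t^0$ are holomorphic cusp forms, so the fact proved in Proposition \ref{prop:desc} shows that $F$ has a nonzero coefficient. With Proposition \ref{prop:surj}, this proves Theorem \ref{thm:lift}.
\end{proof}

\subsection{Forms with nonzero coefficients}
\begin{proposition}\label{prop:exist}
For each type $(a,\epsilon)$ there are discrete series $\pi$ of arbitrarily large gap for which some $\varphi\in S(\pi)$ has a nonzero Fourier coefficient.
\end{proposition}
\begin{proof}
We first find a regular elliptic element of type $(a,\epsilon)$ in $X_1+\mathfrak n^\perp$. The form $X_1$ is an orthogonal sum over the index $j$. If $a_{i-1}<j\le a_i$, the $j$th summand is a regular nilpotent on the span of $u_{i,j},\dots,u_{k,j}$ and their duals. By prescribing the values $X(u^*_{l,j},u^*_{l,j})$ we can give it any distinct nonzero imaginary eigenvalues, and their signs do not depend on this choice.

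To find the signs, let the value at $u^*_{k,j}$ tend to infinity. The largest eigenvalue then has sign $\epsilon_i$. Eliminating the plane of $u_{k,j}$ and $u_{k,j}^*$ leaves a form of the same shape with the opposite sign. So the signs, in decreasing order of the eigenvalues, are $\epsilon_i,\dots,\epsilon_k$. Placing one eigenvalue in each of the blocks $i,\dots,k$ gives the required element.

All positive multiples of $X_1$ are conjugate under the Levi subgroup. So by \cite[Theorem 1.1]{HHO}, this element lies in the wave front set of the tempered representation $L^2(N(\R)\backslash G(\R),\psi_{X_1})$. By \cite[Theorem 1.2]{HHO}, this wave front set is the asymptotic cone of the orbital support. Therefore discrete series $\pi$ of type $(a,\epsilon)$ and arbitrarily large gap occur in it. Such a $\pi$ is integrable, and has a $K$-finite matrix coefficient $f_\infty$ with
\[\int_{N(\R)}f_\infty(n)\psi_{X_1}^{-1}(n)\,dn\ne0.\]

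Form the Poincar\'e series of $f_\infty$ and the characteristic function of a principal congruence subgroup $K_f$. It is a cusp form of type $\pi$. Its $\psi_{X_1}$-coefficient at the identity is a sum over those $\gamma\in G(\Q)$ whose finite part lies in $K_fN(\A_f)$. Divide by the volume of $K_f\cap N(\A_f)$, and let $K_f$ shrink. By dominated convergence only the $\gamma\in N(\Q)$ remain, and they give the nonzero integral above.
\end{proof}

\end{document}
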